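\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[top=1in, bottom=1in, left=1.25in, right=1.25in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\p{\partial}
\def\db{\bar{\partial}}
\def\la{\langle}
\def\ra{\rangle}
\def\w{\widetilde}
\def\CC{\mathbb{C}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title{On Complete K\"ahler Manifolds with Pseudoconvex Boundary and Burns' Theorem in Dimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
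\maketitle

\begin{abstract}
In this paper, we prove that a complete K\"ahler manifold of complex dimension at least two with compact strictly pseudoconvex boundary has finite volume, without any curvature assumption. As a consequence, Burns' theorem on the geometric finiteness of complex hyperbolic Kleinian groups holds in the remaining dimension two. In every dimension, one boundary component of finite area is shown to be sufficient. An embeddability result for three-dimensional CR boundaries is also obtained.
\end{abstract}

\section{Introduction}

In 1998, Napier and Ramachandran \cite{NR2} published a proof of the following theorem of Burns. Let $\Gamma$ be a torsion-free discrete subgroup of $PU(n,1)$ with domain of discontinuity $\Omega\subset S^{2n-1}$, and suppose that the spherical CR manifold $\Omega/\Gamma$ has a compact component. If $n\geq 3$, then the rest of the complex hyperbolic manifold, away from a neighborhood of this component, has finite volume. In particular, $\Gamma$ is geometrically finite. Nothing of the kind is true in real hyperbolic $3$-space, where there are the totally degenerate groups of Bers \cite{Ber}. The proof first fills in the strictly pseudoconvex end by Rossi's theorem \cite{Ros}, and then counts holomorphic sections on the resulting pseudoconcave space. Rossi's theorem is false for $n=2$, and Burns' theorem was left open in this dimension. We refer to Kapovich's survey \cite{Kap} for this problem and its background.

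In 2006, Marinescu and Dinh \cite{MD} showed that for $n=2$ the finiteness of the volume is equivalent to the CR embeddability of the compact component. However, three-dimensional CR manifolds are often not embeddable, and to our knowledge neither of the two conditions has been established in general. Another approach is to construct pluriharmonic functions on K\"ahler manifolds with several ends \cite{Li, NR1}. It needs an extra hypothesis on the remaining ends, such as bounded geometry, while a Kleinian group may have cusps and arbitrarily short closed geodesics.

In this paper, we settle the two-dimensional problem by a Bochner type method. The divergence identities of Siu \cite{Siu} and Sampson \cite{Sam} contain no curvature term of the domain. Chong, Dong, Ren and Yang \cite{CDRY} carried them over to CR manifolds, and used them on complete noncompact Sasakian manifolds under a growth condition on the energy alone. We use the same mechanism on a complete K\"ahler manifold $N$ whose boundary $Y$ is a CR manifold. Finite energy removes the contribution of infinity, however collapsed $N$ may be there, and the contribution of $Y$ is the trace $H_b$ of its Levi form (Proposition 3.1). We apply the identity to potentials which vanish on $Y$ and are free at infinity, so that the whole mass of their Laplacian flows out through $Y$. If $H_b>0$ and $Y$ has a collar of finite volume, this gives the sharp inequality
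$$
\Vol(N)\leq\frac{n-1}{n}\int_Y\frac{1}{H_b}
$$
(Theorem 4.1). For compact $N$, the inequality and the boundary identity behind it are due to Wang \cite{Wan}; see also Martino and Montanari \cite{MM} for domains in $\CC^n$. The scheme of proof goes back to Reilly and Ros (cf. \cite{Ro}). The new point is that $N$ is only assumed to be complete, so that the finiteness of its volume is a conclusion. When $Y$ is compact and $H_b\geq0$, we show that infinite volume can occur only if $Y$ is Levi-flat (Theorem 4.2).

Next, we turn to discrete groups acting on K\"ahler manifolds of pinched negative curvature and of dimension $n\geq2$. We prove that if a single boundary component of the unit neighborhood of the convex core has finite area, then the group is geometrically finite and its domain of discontinuity is connected (Theorems 5.1, 5.2). The component need not be compact, so this goes beyond Burns' theorem for $n\geq 3$ as well. Burns' theorem follows for all $n\geq2$, with torsion allowed (Corollary 5.1).

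Finally, we show that the other condition of Marinescu and Dinh does not depend on curvature either. A compact strictly pseudoconvex CR $3$-manifold is embeddable if and only if it bounds a complete K\"ahler surface (Theorem 6.1, Corollary 6.1). This part is independent of Sections 3--5.

\begin{center}
TABLE OF CONTENTS\\[2pt]
\begin{tabular}{l}
1. Introduction\\
2. Preliminaries\\
3. Bochner type formula\\
4. Finiteness of volume\\
5. Burns type results\\
6. Embeddability of the boundary\\
References
\end{tabular}
\end{center}

\section{Preliminaries}

\subsection{K\"ahler domains and the Levi mean curvature}

Throughout the paper, K\"ahler manifolds have complex dimension $n\geq2$. We denote by $g=\la\cdot,\cdot\ra$ the Riemannian metric, by $\omega$ the K\"ahler form, by $D^2$ the Hessian and by $\Delta$ its trace. Integrals are taken with respect to the Riemannian measures.

\begin{definition}
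A complete K\"ahler domain is a connected closed subset $N$ of a K\"ahler manifold which is the closure of an open set, has a nonempty smooth boundary $Y$, and is complete for its own length metric $d$. We say that $Y$ has a finite collar if $\{x\in N: d(x,Y)<\delta\}$ has finite volume for some $\delta>0$.
\end{definition}

Neither $N$ nor $Y$ is assumed to be compact. A compact boundary always has a finite collar. Fix $o\in N$ and set
$$
\chi_R=\min\{1,(2-d(o,\cdot)/R)_+\}.
$$
By completeness, $\chi_R$ has compact support. Moreover $|\nabla\chi_R|\leq 1/R$, and $\chi_R$ increases to $1$ as $R\to\infty$.

Let $\nu$ be the outer unit normal of $Y$. Choose a local orthonormal frame $e_1,\dots,e_{2n-2}$ of the Levi distribution $TY\cap JTY$.

\begin{definition}
The Levi mean curvature of $Y$ is $H_b=\sum_a\la\nabla_{e_a}\nu,e_a\ra$.
\end{definition}

If a smooth function $u$ is constant on $Y$, then $\nabla u=u_\nu\nu$ on $Y$, and hence
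\be\label{levi}
\sum_aD^2u(e_a,e_a)=u_\nu H_b.
\ee
Taking for $u$ a defining function, we see that $H_b$ is a positive multiple of the trace of the Levi form. Thus $H_b>0$ if $N$ is strictly pseudoconvex, and $H_b\geq0$ if $N$ is pseudoconvex.

\subsection{Convex sets and Kleinian groups}

Let $X$ be a complete simply connected K\"ahler manifold with sectional curvature $\leq-1$. Let $\Gamma$ be a torsion-free discrete group of holomorphic isometries of $X$, and put $M=X/\Gamma$. Given a nonempty closed convex $\Gamma$-invariant set $\w C\subset X$, we write
$$
C=\w C/\Gamma,\qquad \rho=\mathrm{dist}(\cdot,C),\qquad C_r=\{\rho\leq r\}.
$$
The nearest point projection $X\to\w C$ is equivariant and does not increase distances.

\begin{lemma}\label{convex}(cf. \cite{Wal, PP})
On $M\setminus C$, the function $\rho$ is locally $C^{1,1}$ and $|\nabla\rho|=1$. Its gradient lines are the geodesic rays normal to $C$, and they identify $M\setminus C$ with $\{\rho=1\}\times(0,\infty)$. Almost everywhere,
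$$
D^2\rho\geq\tanh\rho\,(g-d\rho\otimes d\rho).
$$
\end{lemma}

It follows that $f=\sinh\rho$ satisfies
\be\label{sinh}
D^2f\geq fg,\qquad |\nabla f|=\cosh\rho
\ee
almost everywhere on $M\setminus C$.

Suppose now that the curvature of $X$ is also bounded below, in which case we say that $X$ is pinched. The main example is the complex hyperbolic space $\mathbb H^n_{\CC}$, with curvature in $[-4,-1]$. Let $\Lambda\subset\p X$ be the limit set of $\Gamma$ and let $\Omega=\p X\setminus\Lambda$. The group is elementary if $\Lambda$ has at most two points. Otherwise we may take for $\w C$ the closed convex hull of $\Lambda$, and then $C$ is called the convex core.

\begin{proposition}\label{bow}(cf. \cite{Bow})
Let $X$ be pinched, let $\Gamma$ be non-elementary and let $C$ be the convex core. Then:\\
(i) the normal rays, together with their endpoints, give an equivariant homeomorphism from $\{x\in X:\mathrm{dist}(x,\w C)=1\}\times(0,\infty]$ onto $(X\setminus\w C)\cup\Omega$;\\
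(ii) $\Gamma$ is geometrically finite if and only if $\Vol(C_r)<\infty$ for one, or equivalently for all, $r>0$.
\end{proposition}

The reader may regard (ii) as the definition of geometric finiteness. Elementary groups are geometrically finite. A discrete group, possibly with torsion, is geometrically finite if it has a geometrically finite subgroup of finite index.

\section{Bochner type formula}

For a real smooth function $u$ on a K\"ahler manifold, let
$$
B=\frac12\big(D^2u(\cdot,\cdot)+D^2u(J\cdot,J\cdot)\big),\qquad B^\circ=B-\frac{\Delta u}{2n}\,g.
$$
Thus $B$ is the orthogonal projection of $D^2u$ onto the $J$-invariant tensors. Its trace is $\Delta u$, and $B=0$ if and only if $u$ is pluriharmonic. Regarding $B$ as an endomorphism, set
\be
V=\Delta u\,\nabla u-2B(\nabla u).
\ee
The term $B(\nabla u)$ is the K\"ahler counterpart, for functions, of the $1$-form $\theta_{W_4}$ in \cite[Section 6]{CDRY}.

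\begin{lemma}\label{div}(cf. \cite{Siu, Sam, Wan})
We have
\be\label{divV}
\dv V=\frac{n-1}{n}(\Delta u)^2-2|B^\circ|^2.
\ee
If $u$ vanishes on the boundary $Y$ of a K\"ahler domain, then $\la V,\nu\ra=H_bu_\nu^2$ on $Y$.
\end{lemma}

\begin{proof}
Choose a local unitary frame $\{Z_\alpha\}$ of type $(1,0)$. Then $B(Z_\alpha,Z_\beta)=0$, $B(Z_\alpha,Z_{\bar\beta})=u_{\alpha\bar\beta}$ and $\Delta u=2\sum u_{\alpha\bar\alpha}$. The form $\p\db u$ is closed and the Levi-Civita connection preserves types, so $u_{\alpha\bar\beta,\gamma}=u_{\gamma\bar\beta,\alpha}$. Hence
$$
(\dv B)(Z_\gamma)=\sum_\alpha u_{\gamma\bar\alpha,\alpha}=\sum_\alpha u_{\alpha\bar\alpha,\gamma}=\frac12Z_\gamma(\Delta u),
$$
that is, $2\dv B=d\Delta u$. Therefore
$$
\dv V=(\Delta u)^2-2\la B,D^2u\ra=(\Delta u)^2-2|B|^2.
$$
Since $|B|^2=|B^\circ|^2+(\Delta u)^2/2n$, we get (\ref{divV}). On $Y$ we have $\nabla u=u_\nu\nu$, and (\ref{levi}) gives
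$$
\la V,\nu\ra=u_\nu\big(\Delta u-D^2u(\nu,\nu)-D^2u(J\nu,J\nu)\big)=u_\nu\sum_aD^2u(e_a,e_a)=H_bu_\nu^2.
$$
\end{proof}

No curvature appears in (\ref{divV}). For this reason the formula can be integrated over any complete K\"ahler domain.

\begin{proposition}\label{bochner}
Let $N$ be a complete K\"ahler domain with $H_b\geq0$. Suppose that $u\in C^\infty(N)$ vanishes on $Y$, that $\int_N|\nabla u|^2<\infty$, and that $\Delta u$ has compact support. Then
\be\label{main}
\int_N|B^\circ|^2+\int_YH_bu_\nu^2\leq\frac{n-1}{n}\int_N(\Delta u)^2.
\ee
\end{proposition}

\begin{proof}
Take $R$ so large that $\chi=\chi_R$ equals $1$ near $\supp\Delta u$. By Lemma \ref{div} and the divergence theorem for $\chi^2V$,
$$
2\int_N\chi^2|B^\circ|^2+\int_Y\chi^2H_bu_\nu^2=\frac{n-1}{n}\int_N(\Delta u)^2+2\int_N\chi\la\nabla\chi,V\ra.
$$
On the support of $\nabla\chi$ we have $V=-2B^\circ(\nabla u)$, so that
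$$
2\chi|\la\nabla\chi,V\ra|\leq\chi^2|B^\circ|^2+4|\nabla\chi|^2|\nabla u|^2.
$$
Consequently
$$
\int_N\chi^2|B^\circ|^2+\int_Y\chi^2H_bu_\nu^2\leq\frac{n-1}{n}\int_N(\Delta u)^2+\frac4{R^2}\int_N|\nabla u|^2.
$$
Letting $R\to\infty$, we obtain (\ref{main}) by monotone convergence.
\end{proof}

\section{Finiteness of volume}

First, we construct the functions to which Proposition \ref{bochner} will be applied. They are not required to decay at infinity, since otherwise a part of their flux could be lost there.

\begin{lemma}\label{potential}
Let $N$ be a complete K\"ahler domain whose boundary $Y$ has a finite collar. Let $\varphi\geq0$ be a smooth function with compact support in the interior of $N$. Then there is a function $u\in C^\infty(N)$ such that
$$
u\geq0,\qquad u|_Y=0,\qquad \Delta u=-\varphi,\qquad \int_N|\nabla u|^2<\infty,
$$
and
\be\label{flux}
\int_Y|u_\nu|=\int_N\varphi.
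\ee
\end{lemma}

\begin{proof}
Let $\mathcal D$ be the space of all $v\in W^{1,2}_{loc}(N)$ with zero trace on $Y$ and $\int_N|\nabla v|^2<\infty$. Every compact set $K\subset N$ lies in a connected relatively compact Lipschitz domain of $N$ that contains an open piece of $Y$. The Poincar\'e inequality on that domain gives $\int_Kv^2\leq c_K\int_N|\nabla v|^2$ for $v\in\mathcal D$. Hence $\mathcal D$ is a Hilbert space under the Dirichlet norm, and $v\mapsto\int\varphi v$ is continuous on it.

Let $u$ be the unique minimizer of $\frac12\int|\nabla v|^2-\int\varphi v$ in $\mathcal D$. Then
\be\label{weak}
\int_N\la\nabla u,\nabla v\ra=\int_N\varphi v\qquad\mbox{for all }v\in\mathcal D.
\ee
By local elliptic regularity, $u$ is smooth up to $Y$ and $\Delta u=-\varphi$. Replacing $u$ by $|u|$ does not increase the functional. Thus $u\geq0$, and so $u_\nu\leq0$.

Set $\eta=(1-d(\cdot,Y)/\delta)_+$, with $\delta$ as in Definition 2.1. Then $\eta$ and $\nabla\eta$ are square integrable, and $1-\eta\in\mathcal D$. By (\ref{weak}),
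\be\label{test}
-\int_N\la\nabla u,\nabla\eta\ra=\int_N\varphi(1-\eta).
\ee
On the other hand, Green's formula for the compactly supported function $\chi_R\eta$ gives
$$
\int_Y\chi_R|u_\nu|=\int_N\varphi\chi_R\eta-\int_N\chi_R\la\nabla u,\nabla\eta\ra-\int_N\eta\la\nabla u,\nabla\chi_R\ra.
$$
The last integral is at most $R^{-1}\|\eta\|_{L^2}\|\nabla u\|_{L^2}$ in absolute value. Letting $R\to\infty$ and using (\ref{test}), we get (\ref{flux}).
\end{proof}

\begin{theorem}\label{volume}
Let $N$ be a complete K\"ahler domain of dimension $n\geq2$. Suppose that its boundary $Y$ has a finite collar and that $H_b>0$. Then
\be\label{HK}
\Vol(N)\leq\frac{n-1}{n}\int_Y\frac1{H_b}.
\ee
In particular, $N$ has finite volume if $Y$ is compact and strictly pseudoconvex.
\end{theorem}

\begin{proof}
We may assume that the right hand side is finite. Take $\varphi\not\equiv0$ as in Lemma \ref{potential} with $\varphi\leq1$, and let $u$ be the corresponding function. By (\ref{flux}), the Cauchy-Schwarz inequality and (\ref{main}),
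$$
\Big(\int_N\varphi\Big)^2\leq\int_Y\frac1{H_b}\cdot\int_YH_bu_\nu^2\leq\frac{n-1}{n}\int_Y\frac1{H_b}\cdot\int_N\varphi^2.
$$
Since $\varphi^2\leq\varphi$, the integral $\int_N\varphi$ is bounded by the right hand side of (\ref{HK}). Now let $\varphi$ increase to $1$ on the interior of $N$.
\end{proof}

\begin{remark}
For the ball of radius $r$ in $\CC^n$ we have $H_b=(2n-2)/r$, and equality holds in (\ref{HK}).
\end{remark}

The next result describes what happens when $H_b$ is allowed to vanish.

\begin{theorem}\label{flat}
Let $N$ be a complete K\"ahler domain of dimension $n\geq2$ with compact boundary $Y$ and $H_b\geq0$. If $N$ has infinite volume, then there is a pluriharmonic function $u\geq0$ on $N$ with $u=0$ and $du\neq0$ along $Y$. In particular, $Y$ is Levi-flat.
\end{theorem}

\begin{proof}
The complement of every ball in $N$ has infinite volume. So we can choose functions $\varphi_j$ as in Lemma \ref{potential}, supported in $\{d(o,\cdot)>j\}$, with $\int\varphi_j=1$ and $\varphi_j\leq1/j$. Then $\int\varphi_j^2\leq1/j$. The corresponding functions $u_j$ are positive in the interior by the strong maximum principle. Fix an interior point $x_0$, and put $c_j=1/u_j(x_0)$.

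On any given compact set, $c_ju_j$ is harmonic for large $j$. These functions are locally bounded in the interior by Harnack's inequality. They are then bounded on a compact collar of $Y$ by the maximum principle. Hence a subsequence converges smoothly on compact subsets of $N$, up to $Y$, to a harmonic function $u\geq0$ with $u(x_0)=1$ and $u|_Y=0$. Hopf's lemma gives $u_\nu<0$ on $Y$. By (\ref{flux}),
$$
c_j=\int_Y|(c_ju_j)_\nu|\longrightarrow\int_Y|u_\nu|<\infty.
$$
For the function $c_ju_j$, the right hand side of (\ref{main}) is at most $c_j^2/j$, which tends to zero. Thus $B^\circ=0$ for the limit $u$. As $u$ is harmonic, it is pluriharmonic.
\end{proof}

\begin{corollary}
A complete K\"ahler domain of dimension $n\geq 2$ whose boundary is compact, pseudoconvex and not Levi-flat has finite volume.
\end{corollary}

\begin{remark}
The product of a compact K\"ahler manifold with a flat half-cylinder $S^1\times[0,\infty)$ shows that the Levi-flat case has to be excluded.
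\end{remark}

\section{Burns type results}

In this section, we use the notations of Section 2.2. For a component $E$ of $M\setminus C$, set
$$
\Sigma_E=E\cap\{1<\rho<2\}.
$$
The level sets of $\rho$ are not smooth in general, so we begin with an approximation in the manner of Greene and Wu \cite{GW}.

\begin{lemma}\label{smooth}
Let $f=\sinh\rho$ and $\varepsilon>0$. There is a smooth function $F$ on $E$ such that
$$
|F-f|<\varepsilon,\qquad|\nabla F-\nabla f|<\varepsilon,\qquad D^2F\geq(f-\varepsilon)g.
$$
\end{lemma}

\begin{proof}
Choose a locally finite partition of unity $\{\zeta_i\}$ on $E$, with each $\zeta_i$ compactly supported in a coordinate chart. Let $f_i$ be a mollification of $f$ in that chart. As the mollification parameter tends to zero, $f_i\to f$ in $C^1$ on $\supp\zeta_i$. The Christoffel symbols and $df$ are continuous, so $D^2f_i$ differs from the mollification of $D^2f$ by a term that tends to zero uniformly. By (\ref{sinh}), $D^2f_i\geq(f-o(1))g$ on $\supp\zeta_i$.

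For $F=\sum\zeta_if_i$ we have $F-f=\sum\zeta_i(f_i-f)$ and
$$
D^2F=\sum\zeta_iD^2f_i+\sum\big(d\zeta_i\otimes d(f_i-f)+d(f_i-f)\otimes d\zeta_i+(f_i-f)D^2\zeta_i\big).
$$
It suffices to choose the $i$-th parameter so small that all the errors coming from the index $i$ add up to less than $2^{-i-1}\varepsilon$.
\end{proof}

\begin{lemma}\label{infinite}
Every component $E$ of $M\setminus C$ has infinite volume.
\end{lemma}

\begin{proof}
Let $c:[0,\infty)\to X$ be a unit speed ray, normal to $\w C$ at $p=c(0)$, whose image in $M$ enters $E$. Since $\Gamma$ acts freely and properly, there is $r\in(0,\frac12)$ such that $\mathrm{dist}(p,\gamma p)\geq2r$ for all $\gamma\neq1$. The projection onto $\w C$ sends $c(s)$ to $p$ and $\gamma c(s)$ to $\gamma p$. Hence $\mathrm{dist}(c(s),\gamma c(s))\geq2r$ too.

The open balls of radius $r$ centered at $c(1),c(2),\dots$ therefore map injectively into $E$. Their images are disjoint, because $|\rho-j|<r$ on the $j$-th one. As the curvature is negative, each has at least the volume of the Euclidean ball of radius $r$.
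\end{proof}

\begin{theorem}\label{shell}
Let $X$ be a complete simply connected K\"ahler manifold of dimension $n\geq2$ with sectional curvature $\leq-1$. Let $\Gamma$ be a torsion-free discrete group of holomorphic isometries, and let $\w C\subset X$ be a nonempty closed convex invariant set. Suppose that $\Vol(\Sigma_E)<\infty$ for some component $E$ of $M\setminus C$. Then\\
(i) $E=M\setminus C$, and
\be\label{core}
\Vol(C_1)\leq\frac1n\Vol(\Sigma_E);
\ee
(ii) $X\setminus\w C$ is connected.
\end{theorem}

\begin{proof}
(i) We have $\sinh2-\sinh1>2$, and $\cosh^2s<4\sinh s$ for $1\leq s\leq2$. Fix $\varepsilon\in(0,1)$ so small that the interval $I=(\sinh1+2\varepsilon,\sinh2-2\varepsilon)$ has length at least $2$, and that
\be\label{four}
(\cosh s+\varepsilon)^2\leq4(\sinh s-\varepsilon),\qquad1\leq s\leq2.
\ee
Take $F$ from Lemma \ref{smooth}. Since $\la\nabla F,\nabla\rho\ra\geq\cosh\rho-\varepsilon>0$, the function $F$ has no critical points and increases along the normal rays. For $t\in I$, set
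$$
N_t=M\setminus\{x\in E:F(x)>t\},\qquad Y_t=\{x\in E:F(x)=t\}.
$$
On $Y_t$ we have $\sinh1+\varepsilon<\sinh\rho<\sinh2-\varepsilon$. So $Y_t$ is a smooth hypersurface, closed in $M$, and it is the boundary of the closed set $N_t$. It is nonempty, since it meets each normal ray in $E$. A neighborhood of $Y_t$ of fixed positive width lies in $\Sigma_E$, and thus has finite volume. Each point of $N_t\setminus C$ is joined to the connected set $C$ by a normal segment inside $N_t$. Hence $N_t$ is a complete K\"ahler domain whose boundary has a finite collar.

By (\ref{levi}) and Lemma \ref{smooth}, the Levi mean curvature of $Y_t$ satisfies
$$
H_b\geq\frac{(2n-2)(\sinh\rho-\varepsilon)}{|\nabla F|}>0.
$$
The co-area formula and (\ref{four}) yield
$$
\int_I\Big(\int_{Y_t}\frac1{H_b}\Big)dt\leq\int_{\Sigma_E}\frac{|\nabla F|^2}{(2n-2)(\sinh\rho-\varepsilon)}\leq\frac{2}{n-1}\Vol(\Sigma_E).
$$
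Thus $\int_{Y_t}H_b^{-1}\leq\Vol(\Sigma_E)/(n-1)$ for some $t\in I$. For this $t$, Theorem \ref{volume} gives
$$
\Vol(N_t)\leq\frac1n\Vol(\Sigma_E)<\infty.
$$
The set $N_t$ contains $C_1$, which proves (\ref{core}). It also contains every component of $M\setminus C$ other than $E$. By Lemma \ref{infinite}, there is no such component.

(ii) Let $\w E$ be a component of $X\setminus\w C$ lying over $E$, and let $\Gamma_0$ be its stabilizer in $\Gamma$. The covering $X/\Gamma_0\to M$ maps $\w E/\Gamma_0$ isometrically onto $E$ and preserves the distance to the convex set. So (i) applies to $\Gamma_0$, with the same set $\w C$. It shows that $(X\setminus\w C)/\Gamma_0=\w E/\Gamma_0$, that is, $X\setminus\w C=\w E$.
\end{proof}

\begin{theorem}\label{finite}
Let $X$ be a pinched negatively curved, complete and simply connected K\"ahler manifold of dimension $n\geq2$. Let $\Gamma$ be a non-elementary torsion-free discrete group of holomorphic isometries with $\Omega\neq\emptyset$, and let $C$ be its convex core. Then the following conditions are equivalent:\\
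(a) $\Vol(\Sigma_E)<\infty$ for some component $E$ of $M\setminus C$;\\
(b) $\Gamma$ is geometrically finite.\\
If they hold, then $\Omega$ is connected. They hold whenever $\Omega/\Gamma$ has a compact component.
\end{theorem}

\begin{proof}
By Proposition \ref{bow}(i), the set $M\setminus C$ is nonempty. Condition (a) implies (b) by (\ref{core}) and Proposition \ref{bow}(ii). Conversely, (b) gives $\Vol(C_2)<\infty$, and hence (a). The connectedness of $\Omega$ follows from Theorem \ref{shell}(ii) and Proposition \ref{bow}(i). Finally, a compact component of $\Omega/\Gamma$ corresponds to a component $E$ for which $E\cap\{\rho=1\}$ is compact. Then $\Sigma_E$ is relatively compact, and (a) holds.
\end{proof}

\begin{remark}
When $X$ is pinched, the principal curvatures of the level sets of $\rho$ are bounded for $1\leq\rho\leq2$ (cf. \cite{PP}). The normal flow then distorts their areas by bounded factors. So (a) says precisely that one component of $\p C_1$ has finite area.
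\end{remark}

Now we can prove Burns' theorem in all dimensions, including $n=2$.

\begin{corollary}\label{burns}
Let $\Gamma$ be a discrete subgroup of $PU(n,1)$, $n\geq2$, possibly with torsion. Suppose that $\Omega/\Gamma$ has a compact component. Then $\Omega$ is connected and $\Gamma$ is geometrically finite. If $\Gamma$ is non-elementary, then the complement in $\mathbb H^n_{\CC}/\Gamma$ of any neighborhood of $\Omega/\Gamma$ has finite volume.
\end{corollary}

\begin{proof}
Let $\Omega_0$ be a component of $\Omega$ over the compact component, and let $\Gamma_0$ be its stabilizer. This group acts properly and cocompactly on the connected manifold $\Omega_0$, so it is finitely generated. By Selberg's lemma, it has a torsion-free subgroup $\Gamma_1$ of finite index. The domain of discontinuity $\Omega_1$ of $\Gamma_1$ contains $\Omega$. The set $\Omega_0/\Gamma_1$ is open and compact in $\Omega_1/\Gamma_1$, so $\Omega_0$ is a component of $\Omega_1$.

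If $\Gamma_1$ is non-elementary, then $\Omega_1$ is connected and $\Gamma_1$ is geometrically finite by Theorem \ref{finite}. The same is true if $\Gamma_1$ is elementary, since $\Omega_1$ is then $S^{2n-1}$ with at most two points removed. In both cases $\Omega_1=\Omega=\Omega_0$. Hence $\Gamma=\Gamma_0$, which contains $\Gamma_1$ with finite index.

For the last assertion we may replace $\Gamma$ by $\Gamma_1$. Since $\Omega/\Gamma_1$ is compact, Proposition \ref{bow}(i) shows that each of its neighborhoods contains $\{\rho>r\}$ for some $r$. The complement lies in $C_r$, which has finite volume.
\end{proof}

\begin{remark}
Together with the equivalence of Marinescu and Dinh \cite{MD}, Corollary \ref{burns} shows that a compact component of $\Omega/\Gamma$ is an embeddable CR manifold for every non-elementary torsion-free discrete $\Gamma\subset PU(2,1)$.
\end{remark}

\section{Embeddability of the boundary}

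In this section, $n=2$. On a compact CR $3$-manifold $Y$, the operator $\db_b$ is understood with its maximal domain in $L^2$. We will use the following three known results.

\begin{proposition}\label{kohn}(cf. \cite{Ko1, Ko2})
A compact strictly pseudoconvex CR $3$-manifold is embeddable in some $\CC^k$ if and only if $\db_b$, acting on functions, has closed range in $L^2$. In this case there is a compact operator $G$ such that $h-\Pi h=G\db_bh$ for all $h$ in the domain of $\db_b$, where $\Pi$ is the orthogonal projection onto $\Ker\db_b$.
\end{proposition}

\begin{proposition}\label{leray}(cf. \cite{KS, Ran})
Let $D=\{r<0\}\subset\CC^2$ be a smoothly bounded domain, where the real Hessian of $r$ is positive definite. For a suitable smooth measure $d\lambda$ on $\p D$, the boundary values of the Leray transform
\be\label{L}
Lh(z)=\int_{\p D}\frac{h(\xi)\,d\lambda(\xi)}{\big(\sum_k\frac{\p r}{\p\xi_k}(\xi)(\xi_k-z_k)\big)^2}
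\ee
define a bounded projection $L$ of $L^2(\p D)$ onto $\Ker\db_b$. For $z\in\overline D$, the denominator vanishes only when $z=\xi$.
\end{proposition}

\begin{proposition}\label{dem}(cf. \cite{Dem})
Let $(W,\omega)$ be a K\"ahler surface which admits some complete K\"ahler metric. Let $w$ be a bounded smooth plurisubharmonic function on $W$. Suppose that $\alpha$ is a $\db$-closed $L^2$ form of type $(2,1)$, and that $\sqrt{-1}\p\db w\geq c\,\omega$ on $\supp\alpha$ for a constant $c>0$. Then there is a $(2,0)$-form $v$ with $\db v=\alpha$ and $\|v\|_{L^2}\leq A\|\alpha\|_{L^2}$, where $A$ depends only on $c$ and $\sup|w|$.
\end{proposition}

Proposition \ref{dem} needs no curvature condition, but it produces $(2,0)$-forms rather than functions. We therefore work with the canonical bundle $K_Y$, whose sections are the restrictions of $(2,0)$-forms to $Y$. On these sections, $\db_b$ is the exterior derivative $d$ of $Y$.

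\begin{lemma}\label{closed}
Let $N$ be a complete K\"ahler domain of dimension two with compact strictly pseudoconvex boundary $Y$. Then $d$ has closed range on the $L^2$ sections of $K_Y$.
\end{lemma}

\begin{proof}
Choose a defining function $\psi$ near $Y$ which is strictly plurisubharmonic and has no critical points on a compact two-sided collar $\{|\psi|\leq3\delta\}$. For $0<t<\delta$, consider the open set $W_t=N\cup\{|\psi|<t\}$.

Let $\tau$ be a smooth convex function on $\mathbb R$ which vanishes on $(-\infty,-2\delta]$ and has $\tau'>0$ elsewhere. Then $w=\tau(\psi)$, extended by zero over the rest of $N$, is bounded and plurisubharmonic on $W_t$. It satisfies $\sqrt{-1}\p\db w\geq c\,\omega$ on $\{-\delta\leq\psi<t\}$. Similarly, let $\sigma$ be a smooth convex nondecreasing function on $(-\infty,t)$ which vanishes on $(-\infty,-2\delta]$ and has $\sigma''(s)=(t-s)^{-2}$ near $t$. Since $N$ is complete, $\omega+\sqrt{-1}\p\db\sigma(\psi)$ is a complete K\"ahler metric on $W_t$. Thus Proposition \ref{dem} applies on $W_t$ to forms supported in $\{\psi\geq-\delta\}$.

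A strictly pseudoconvex hypersurface is strictly convex in suitable local coordinates. So we can cover $Y$ by finitely many holomorphic charts $U_i\subset\{|\psi|<\delta\}$, and find domains $D_i\subset\CC^2$ as in Proposition \ref{leray} with $\overline{D_i}\cap U_i=N\cap U_i$. Let $L_i$ and $\Pi_i$ be the Leray transform and the orthogonal projection on $\p D_i$. Choose a partition of unity $\{\zeta_i\}$ on $Y$ subordinate to this cover, and functions $\chi_i\in C_c^\infty(U_i)$ equal to $1$ near $\supp\zeta_i$. Denote by $\kappa_i$ the coordinate form $dz^1\wedge dz^2$ of $U_i$.

The compact sets $\supp d\chi_i\cap\overline{D_i}$ and $\supp\zeta_i$ are disjoint. We can therefore fix $t$ so small that, for each $i$, the kernel of $L_i$ is smooth, and holomorphic in $z$, for $\xi\in\supp\zeta_i$ and $z$ near $\supp d\chi_i\cap\overline{W_t}$.

Now suppose that the range is not closed. Then there are sections $s_j$ of $K_Y$ with
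$$
\|s_j\|_{L^2}=1,\qquad s_j\perp\Ker d,\qquad\|ds_j\|_{L^2}\to0.
$$
Every weak limit of a subsequence lies both in $\Ker d$ and in its orthogonal complement. Hence $s_j\to0$ weakly. Write $\zeta_is_j=h_{ij}\kappa_i$, and extend $h_{ij}$ by zero to $\p D_i$. Then $h_{ij}\to0$ and $\db_bh_{ij}\to0$ weakly as $j\to\infty$. By Proposition \ref{kohn} applied to $\p D_i$, we have $(1-\Pi_i)h_{ij}\to0$ strongly. Since $L_i\Pi_i=\Pi_i$, it follows that
\be\label{small}
(1-L_i)h_{ij}=(1-L_i)(1-\Pi_i)h_{ij}\longrightarrow0\qquad\mbox{in }L^2(\p D_i).
\ee

By the choice of $t$, the integral (\ref{L}) defines $L_ih_{ij}$ as a holomorphic function near $\supp d\chi_i\cap\overline{W_t}$. There it tends to zero together with all its derivatives, because $h_{ij}\to0$ weakly. Hence
$$
\alpha_j=\sum_i(L_ih_{ij})\,\db\chi_i\wedge\kappa_i
$$
is a smooth $\db$-closed $(2,1)$-form on $W_t$, supported in $\{\psi\geq-\delta\}$, and $\alpha_j\to0$ uniformly with all derivatives. Proposition \ref{dem} gives $(2,0)$-forms $v_j$ on $W_t$ with $dv_j=\db v_j=\alpha_j$ and $v_j\to0$ in $L^2$. Since $Y$ is a compact subset of $W_t$, interior elliptic estimates show that $v_j$ is smooth and that $v_j\to0$ uniformly on $Y$.

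Consider the section
$$
s_j'=\sum_i\chi_i(L_ih_{ij})\kappa_i-v_j|_Y
$$
of $K_Y$. The functions $L_ih_{ij}$ are CR, so $ds_j'=\alpha_j|_Y-dv_j|_Y=0$. On the other hand, $s_j=\sum_i\chi_ih_{ij}\kappa_i$. By (\ref{small}),
$$
s_j-s_j'=\sum_i\chi_i\big((1-L_i)h_{ij}\big)\kappa_i+v_j|_Y\longrightarrow0\qquad\mbox{in }L^2(Y).
$$
This is impossible, since $s_j$ has distance $1$ from $\Ker d$.
\end{proof}

\begin{theorem}\label{embed}
Let $N$ be a complete K\"ahler domain of dimension two with compact strictly pseudoconvex boundary $Y$. Then $Y$ is CR embeddable in some $\CC^k$.
\end{theorem}

\begin{proof}
For a smooth function $h$ and a smooth section $s$ of $K_Y$, the $3$-form $dh\wedge s$ depends only on $\db_bh$ and $s$. The wedge product identifies the $(0,1)$-forms on $Y$ with the dual of $K_Y$, twisted by the $3$-forms. By Stokes' theorem,
$$
\int_Y\db_bh\wedge s=-\int_Yh\,ds.
$$
Thus $\db_b$ on functions and $-d$ on $K_Y$ are formal transposes of each other. They are first order operators on a closed manifold, so their minimal and maximal domains agree by Friedrichs' lemma. Hence they are transposes as closed operators. By Lemma \ref{closed} and the closed range theorem, $\db_b$ has closed range on functions. The conclusion follows from Proposition \ref{kohn}.
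\end{proof}

Conversely, Lempert \cite{Lem} proved that a connected compact embeddable strictly pseudoconvex CR $3$-manifold bounds a strictly pseudoconvex domain in a smooth projective surface. This gives the following characterization.

\begin{corollary}
A connected compact strictly pseudoconvex CR $3$-manifold is embeddable if and only if it is the strictly pseudoconvex boundary of a complete K\"ahler domain.
\end{corollary}

\end{document}
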